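\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\P{\mathcal P}\def\C{\mathcal C}\def\L{\mathcal L}
\def\F{\mathcal F}\def\G{\mathcal G}
\def\eps{\epsilon}\def\ad{\mathop{\rm ad}\nolimits}

\begin{document}

\title{A uniform spectral gap for noisy quantum Anosov maps,\\ down to the quantum scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a quantized Anosov map of the torus, acting in dimension $N$ and followed at each step by a random translation of size $\eps$. Its spectrum is known to approach the classical one when $N\to\infty$ at fixed $\eps$. Here both parameters vary freely. For every smooth area-preserving Anosov map which is not smoothly conjugate to a linear one, we prove that the spectral gap is bounded below uniformly in the range $\eps\gtrsim 1/N$. For Gaussian noise the gap is of exact order $e^{-\pi/(\eps N)^2}$, so it stays open if and only if $\eps N$ stays away from zero. This is false for linear maps, which may need $\eps N\gtrsim\sqrt{\log N}$. The proof rests on an uncertainty principle for pairs of orbits, which holds because the stable holonomies of a nonlinear map are nowhere affine.
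\end{abstract}

\section*{Introduction}

An Anosov map forgets its initial state exponentially fast, and weak noise does not spoil this. The Perron--Frobenius operator, followed by a diffusion of width $\eps$, has a spectral gap which stays open as $\eps\to0$ \cite{BKL,GL}. A quantized map is a unitary matrix of size $N=(2\pi\hbar)^{-1}$ and has no gap. In the quantum system a gap can only come from the noise, and one would like to know how much noise is required.

Nonnenmacher \cite{N} proved that for \emph{fixed} $\eps$ the spectrum of the noisy quantum propagator converges to the classical one as $N\to\infty$. He noted that the limits $N\to\infty$ and $\eps\to0$ do not commute. He also noted that classical behaviour of the spectrum requires $\eps N\gg1$, and asked whether this suffices. For linear maps he found an obstruction, due to short quantum periods, which disappears only when $\eps N\gg\sqrt{\log N}$. For nonlinear maps he conjectured convergence at $\eps=\log N/N$.

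The joint limit has since been explored numerically \cite{GS}, and recent applications still take the two limits one after the other \cite{GGW}. Fannjiang, Nonnenmacher and Wo\l owski \cite{FNW} proved that the relaxation time is logarithmic for Anosov maps when $\eps\ge\hbar^{1/E}$, for some $E>1$, and for linear maps when $\eps\ge C\hbar$. By itself, a logarithmic relaxation time only yields a gap of order $1/\log(1/\eps)$. For Lindblad equations, the quantum and classical evolutions are known to agree beyond the Ehrenfest time when $\eps\gg\hbar^{2/3}$ \cite{HRR,GZ}. Uniform gaps at the scale $1/N$ are known for channels which mix several non-commuting linear maps \cite{GE}.

We show that the logarithmic obstruction is a peculiarity of linear maps. For \emph{every} nonlinear Anosov map, the quantum and classical spectra agree in a fixed outer annulus throughout the range $\eps\gtrsim1/N$ (Theorem~\ref{t:main}). For Gaussian noise we obtain the order of the gap for all small $\eps$ (Corollary~\ref{c:gauss}), which shows that this range is optimal. The question of \cite{N} thus has a positive answer for the gap. We do not identify the eigenvalues below the gap with Ruelle resonances.

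A density matrix is carried by pairs of orbits $(x_t,y_t)$, and noise at the scale $1/N$ damps a pair only while $x_t$ and $y_t$ are macroscopically apart. Pairs which always stay together reproduce the classical dynamics. The dangerous pairs separate briefly and then come back. We prove that for a nonlinear map a single such excursion costs a negative power of $N$.

Several ingredients come from earlier work. The expansion into words follows \cite{A,DJN}. Bounding an uncertainty principle by an additive energy is due to Dyatlov and Zahl \cite{DZ}; see \cite{CD} for another use of nonlinearity at the critical dimension. The cocycle of Section~\ref{s:hol} is a variant of the Anosov cocycle of Hurder and Katok \cite{HK}. Leclerc \cite{Le}, building on Tsujii and Zhang \cite{TZ}, proved an averaged non-concentration estimate for the function $\Delta$ used there. We need such an estimate for each individual holonomy, and prove it directly.

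Sections~\ref{s:classical} and~\ref{s:pairs} are purely classical. Section~\ref{s:quantum} states the theorems and reduces them to one lemma, which is proved in Section~\ref{s:proof}. Section~\ref{s:linear} treats linear maps.

\section{Classical noisy evolution}\label{s:classical}

\subsection{Nonlinear Anosov maps}

Let $M$ be a $C^\infty$ Anosov diffeomorphism of $\T^2$ preserving $dq\wedge dp$. We use the same letter for a lift to $\R^2$. Its linear part $A\in SL(2,\Z)$ has eigenvalues of moduli $\lambda^{\pm1}$, with $\lambda>1$. The positive constants $C,c$ may change from line to line, and $F\asymp G$ means $cG\le F\le CG$.

We freely use bounded distortion, shadowing, mixing and the Liv\v sic theorem \cite{KH}, as well as the following facts.

\begin{itemize}
\item There is a bi-H\"older homeomorphism $\Psi$ with $\Psi M=A\Psi$. It straightens the stable and unstable foliations, and we use it to orient them. On $\R^2$, each stable leaf meets each unstable leaf exactly once.

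\item The unit vector fields $e^u,e^s$ along these foliations are $C^{1+\alpha}$ for some $\alpha>0$ \cite{HK}. Put $J_t(x)=|dM^t(x)e^u(x)|$ and $\phi=\log J_1$. Then $ce^{\Lambda_-t}\le J_t\le Ce^{\Lambda_+t}$ for some $\Lambda_\pm>0$. Area preservation gives $|dM^te^s|\asymp1/J_t$.

\item Unstable leaves have \emph{affine parametrizations} $\Phi_x:\R\to W^u(x)$ \cite{KL}. These are uniformly smooth on bounded intervals, with $\Phi_x(0)=x$, $\Phi_x'(0)=e^u(x)$ and $M\Phi_x(u)=\Phi_{Mx}(\pm J_1(x)u)$. The sign is that of ${\rm tr}A$. Two such parametrizations of the same leaf differ by an affine map, and
\begin{equation}\label{e:Phi}
\log|\Phi_x'(u)|=\sum_{t<0}\big[\phi(M^t\Phi_x(u))-\phi(M^tx)\big].
\end{equation}
\end{itemize}

We call $M$ \emph{nonlinear} if two of its periodic orbits have different Lyapunov exponents. If all these exponents agree, Pesin's formula shows that they equal $\log\lambda$, and then $\Psi$ is smooth \cite{dlL}. So ``nonlinear'' means exactly ``not smoothly conjugate to $A$'', which is an open and dense condition.

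\subsection{Coarse-grained classical propagator}

Let $K$ be an even Schwartz probability density on $\R^2$, for instance compactly supported or Gaussian. Let $D_\eps$ be the convolution on $\T^2$ with $\eps^{-2}K(\cdot/\eps)$. Put $\P_Mf=f\circ M^{-1}$ and $\P_\eps=D_\eps\P_M$, and let $L_0^2$ be the space of zero-mean densities. The next lemma is essentially known.

\begin{lemm}\label{l:classical}
There are $\eps_0,\gamma_0>0$ such that $\|\P_\eps^t\|_{L_0^2}\le\eps^{-1}e^{-\gamma_0t}$ for all $\eps\le\eps_0$ and $t\ge0$.
\end{lemm}

\begin{proof}
By \cite{GL} and \cite[Section 3]{DFGV}, for any area-preserving maps $M_1,\dots,M_t$ in a small $C^4$ neighbourhood of $M$, and any $g$ of zero mean,
\[
\Big|\int f\,\P_{M_t}\cdots\P_{M_1}g\Big|\le Ce^{-ct}\|f\|_{C^3}\|g\|_{C^3}.
\]
Outside an event of probability $t\,O(\eps^\infty)$, the operator $\P_\eps^t$ is an average of such products. Since $\|D_\eps\|_{L^2\to C^3}\le C\eps^{-4}$, we get $\|\P_\eps^{t+2}\|_{L^2_0}\le C\eps^{-8}e^{-ct}+t\,O(\eps^\infty)$. This is at most $\eps$ for some $t\le C\log(1/\eps)$, and the lemma follows by taking powers.
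\end{proof}

\section{Pairs of orbits of a nonlinear map}\label{s:pairs}

For $\zeta\in\T^2$ put $g_\zeta=\Psi^{-1}(\Psi(\cdot)-\zeta)$. These maps are uniformly H\"older in both $x$ and $\zeta$. They preserve both oriented foliations and satisfy $Mg_\zeta=g_{A\zeta}M$. Every pair of orbits is of the form $y_t=g_{\zeta_t}x_t$, where $\zeta_t=\Psi x_t-\Psi y_t$ is an orbit of $A$.

Along an unstable leaf, $g_\zeta$ is represented by the increasing function
\[
f_{x,\zeta}=\Phi_{g_\zeta x}^{-1}\circ g_\zeta\circ\Phi_x,\qquad f_{x,\zeta}(0)=0.
\]
These functions are uniformly H\"older on bounded intervals. For a linear map they are all equal to the identity.

\subsection{Stable holonomies are nowhere affine}\label{s:hol}

If $\zeta$ is a stable vector of $A$, then $f_{x,\zeta}$ is a stable holonomy written in affine parameters.

\begin{lemm}\label{l:hol}
Let $M$ be nonlinear and fix $c_*>0$. There are $C>0$ and $\beta_0\in(0,1)$ with the following property. For every $x$ and every stable vector $\zeta$ with $c_*\le|\zeta|\le1$, the function $h=f_{x,\zeta}$ satisfies
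\[
\Big|\int_{-1}^1e^{2\pi i(\xi_1u+\xi_2h(u))}\,du\Big|\le C(1+|\xi|)^{-\beta_0},\qquad\xi\in\R^2.
\]
\end{lemm}

\begin{proof}
\emph{Step 1: a cocycle.} A rectangle is a region $R\subset\R^2$ bounded by unstable arcs $[x_1,x_2]$, $[y_1,y_2]$ and stable arcs $[x_1,y_1]$, $[x_2,y_2]$. Put
\[
\Box_t(R)=\phi(M^tx_2)-\phi(M^tx_1)-\phi(M^ty_2)+\phi(M^ty_1),\qquad
\Delta(R)=\sum_{t\in\Z}\Box_t(R).
\]
The series converges, because $|\Box_t(R)|$ is at most $C$ times the total length of either pair of opposite sides of $M^tR$.

Let $\omega$ be the one-form with $\omega(e^u)=d\phi(e^u)$ and $\omega(e^s)=0$. After decreasing $\alpha$ it is $C^{1+\alpha}$ (Appendix~\ref{a:reg}). Hence $d\omega=a\,dq\wedge dp$ with $a$ H\"older, and Stokes' formula gives
\begin{equation}\label{e:stokes}
\Box_t(R)=\pm\int_Ra\circ M^t,
\end{equation}
the sign being fixed by the orientation of $R$.

We claim that $a$ has a nonzero sum along some periodic orbit. Otherwise $a$ is a continuous coboundary, the sum of \eqref{e:stokes} telescopes, and mixing gives $\Delta\equiv0$. Define
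\[
\Theta(x,y)=\sum_{t\ge0}[\phi(M^tx)-\phi(M^ty)]
\quad\text{or}\quad
\Theta(x,y)=-\sum_{t<0}[\phi(M^tx)-\phi(M^ty)],
\]
according to whether $x,y$ lie on the same stable or the same unstable leaf. The sum of $\Theta$ around a rectangle is $\Delta$. So there is a function $\psi$ on $\R^2$ with $\Theta(x,y)=\psi(y)-\psi(x)$.

The functions $\psi(\cdot+\nu)-\psi$, for $\nu\in\Z^2$, and $\psi\circ M-\psi-\phi$ are constant along both foliations, hence constant. The first constant is additive in $\nu$. The second identity shows that it is unchanged under $\nu\mapsto A\nu$, so it vanishes. Thus $\phi$ is a constant plus a coboundary on $\T^2$, which contradicts nonlinearity.

\emph{Step 2: increments of $\log h'$.} With respect to arclength, the holonomy has Jacobian $\exp\Theta(x',g_\zeta x')$ at $x'$. Together with \eqref{e:Phi}, this shows that $\log h'$ is uniformly bounded and H\"older on $[-1,1]$. It also gives
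\[
\log h'(u_2)-\log h'(u_1)=\Delta(R_I),\qquad I=[u_1,u_2],
\]
where $R_I$ is the rectangle between $\Phi_x(I)$ and $g_\zeta\Phi_x(I)$. Its area satisfies $|R_I|\asymp|I|$.

Let $n(I)\ge0$ be the first time at which $M^t\Phi_x(I)$ has length at least one. For $0\le t<n(I)$, the diameter of $M^tR_I$ is $O(e^{-ct}+e^{-c(n(I)-t)})$, and we use \eqref{e:stokes}. The terms $\Box_t$ with $t<0$ add up to $O(|I|)$. So do those with $t\ge n(I)$, since at time $n(I)$ the stable sides have length $\asymp|I|$. Therefore, for every $u\in I$,
\begin{equation}\label{e:birk}
\Delta(R_I)=\pm|R_I|\,\big(S_{n(I)}(u)+O(1)\big),\qquad
S_n(u)=\sum_{0\le t<n}a(M^t\Phi_x(u)).
\end{equation}

\emph{Step 3: non-concentration.} Fix a large number $\Gamma$. Every interval $I\subset[-1,1]$ contains an interval $I_1$, with $|I_1|\ge c_\Gamma|I|$, on which $|S_{n(I_1)}|\ge\Gamma$.

Indeed, $M^{n(I)}\Phi_x(I)$ meets the stable leaf of the periodic point of Step 1, at a bounded distance from that point. For the corresponding $u\in I$ we have $S_{n(I)+j}(u)-S_{n(I)}(u)=j\bar a+O(1)$, with $\bar a\ne0$. For a suitable $j=j(\Gamma)$, one of these two sums is much larger than $\Gamma$ in modulus. Accordingly we take $I_1=I$, or an interval $I_1\ni u$ with $n(I_1)=n(I)+j+O(1)$.

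Let $u_0$ be the left end of $I_1$. For $I_2=[u_0,u]\subset I_1$ we have $|n(I_2)-n(I_1)|\le C+C\log(|I_1|/|I_2|)$. So \eqref{e:birk} gives
\[
\log h'(u)-\log h'(u_0)=\pm S_{n(I_1)}(u_0)\,|R_{[u_0,u]}|+O(|I_1|),
\]
with an error independent of $\Gamma$. For any level $l\in\R$, the set $\{u\in I_1:|\log h'(u)-l|\le|I_1|\}$ therefore has diameter at most $C|I_1|/\Gamma\le|I_1|/2$.

Consequently there is $\theta>0$ such that every interval $I$ with $|I|\ge\sigma/\theta$ contains an interval of length $\theta|I|$ on which $|\log h'-l|>\sigma$. Cut $I$ into $\lceil2/\theta\rceil$ equal parts, discard one lying in that interval, and iterate. For some $\gamma_1>0$ this yields
\begin{equation}\label{e:nc}
\big|\{u\in[-1,1]:|\log h'(u)-l|\le\sigma\}\big|\le C\sigma^{\gamma_1},\qquad l\in\R,\ \sigma>0.
\end{equation}

\emph{Step 4: Fourier decay.} Let $\alpha\le1$ be a H\"older exponent of $h'$, and let $|\xi|$ be large. Cut $[-1,1]$ into intervals of length $\asymp|\xi|^{-1+\alpha/4}$. Replacing $h$ on each of them by its tangent at the centre costs $O(|\xi|^{-\alpha/2})$.

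The intervals whose centre satisfies $|\xi_1+\xi_2h'|\ge|\xi|^{1-\alpha/8}$ contribute $O(|\xi|^{-\alpha/8})$ in total. The others exist only if $|\xi_2|\asymp|\xi|$. They lie in $\{|h'+\xi_1/\xi_2|\le C|\xi|^{-\alpha/8}\}$, whose measure is $O(|\xi|^{-\gamma_1\alpha/8})$ by \eqref{e:nc}.
\end{proof}

\subsection{Excursions and words}\label{s:words}

Fix $\delta_1$ so small that any orbit segment $(\zeta_t)_{t_1\le t\le t_2}$ of $A$ staying within $2\delta_1$ of the origin lifts to an orbit segment near $0\in\R^2$. Its stable and unstable components then satisfy
\begin{equation}\label{e:run}
|\zeta_t^s|\le C\lambda^{t_1-t},\qquad|\zeta_t^u|\le C\lambda^{t-t_2}.
\end{equation}
Choose $\delta_0,\delta_2>0$ such that, on the torus, $|x-y|\le2\delta_0$ implies $|\Psi x-\Psi y|\le\delta_1$, and $|x-y|\ge\delta_0/4$ implies $|\Psi x-\Psi y|\ge\delta_2$.

Let $w\in\{0,1\}^n$ be a word with $|w|$ letters equal to $1$. A pair of orbits \emph{follows} $w$ if $|x_t-y_t|\le2\delta_0$ whenever $w_t=0$, and $|x_t-y_t|\ge\delta_0/4$ whenever $w_t=1$. In that case
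\begin{equation}\label{e:follow}
|\zeta_t|\le\delta_1\ \text{ if }w_t=0,\qquad|\zeta_t|\ge\delta_2\ \text{ if }w_t=1.
\end{equation}
Property \eqref{e:follow} has two consequences.

\begin{itemize}
\item[(i)] If $w$ has $k$ ones in $[t,t']$, then $|\log J_{t'-t}(x)-\log J_{t'-t}(g_{\zeta_t}x)|\le C(1+k)$ for every $x$. Indeed, by \eqref{e:run} each string of zeros contributes $O(1)$.

\item[(ii)] The orbits satisfying \eqref{e:follow} fall into at most $C^{|w|}$ \emph{classes}, and two orbits of the same class differ at time $t$ by at most $C\lambda^{-\min(t,n-t)}$. To see this, partition $\T^2$ into cells of diameter at most $\delta_1$, record the cell visited at each time with $w_t=1$, and apply \eqref{e:run} to the difference of the two orbits.
\end{itemize}

\subsection{An intersection estimate}

A \emph{monotone curve} is a curve in $\R^2$ along which both coordinates are nondecreasing. Its part inside a box with sides $l,l'$ has length at most $l+l'$. We write $\C^r$ for the $r$-neighbourhood of a set $\C$.

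The next proposition says that, after an excursion, most translates of one monotone curve along the graph of $f_{x,\zeta}$ have a small overlap with another.

\begin{prop}\label{p:energy}
Let $M$ be nonlinear. There are $C,c>0$ with the following property. Suppose that $(\zeta_t)$ satisfies \eqref{e:follow} for $0\le t\le t_*+m$, that $w_{t_*}=1$, and that $w$ has at most $k$ ones in this range. Suppose $\ell=1/J_{t_*}(x)\le1$, and let $\G$ be the graph of $f_{x,\zeta_0}$ over $I=[-\ell,\ell]$. Let $\C,\C'$ be monotone curves, with $\C$ of length at most $\L$, where $\L\ge\ell$. If $r\le C^{-k}e^{-\Lambda_+m}\ell$, then
\[
\int_{\G^r}\big|\C^r\cap(\C'^{\,r}-p)\big|\,dp\le C^ke^{-cm}\,(r\ell)(r\L).
\]
\end{prop}

\begin{proof}
\emph{Step 1: scales.} Write $f=f_{x,\zeta_0}$, $y=g_{\zeta_0}x$, $p(u)=(u,f(u))$ and $x_t(u)=M^t\Phi_x(u)$. Put
\[
\ell_t(u)=|(M^t\Phi_x)'(u)|^{-1},\quad
\ell_t'(u)=|(M^t\Phi_y)'(f(u))|^{-1},\quad
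Q_t(u)=[-\ell_t,\ell_t]\times[-\ell_t',\ell_t'].
\]
By (i), $C^{-k}\le\ell_t/\ell_t'\le C^k$. Since the parametrizations are affine, we have the exact rescaling
\begin{equation}\label{e:rescale}
p(u+\ell_tz)-p(u)=\big(\ell_tz,\ \pm\ell_t'\,f_{x_t(u),\zeta_t}(\pm z)\big),
\end{equation}
with the same sign in both places.

For $t\ge t_*$ we have $\ell_t\le C\ell$ on $I$. We can therefore cut $I$ into \emph{$t$-intervals} of length $\asymp\ell_t$ with two properties. On each of them, $\ell_t$ and $\ell_t'$ vary by a bounded factor. Moreover $p(u)-p(\tilde u)\in\frac12Q_t(\tilde u)$ for any two of its points, by \eqref{e:rescale} and equicontinuity.

For a box $Q=[-l,l]\times[-l',l']$, let
\[
S(u,Q)=\C\cap(\C'-p(u)+Q),
\]
and let $Z(u,Q)$ be $l$ times the least number of translates of $Q$ covering $S(u,Q)$. Put $Z_t(u)=Z(u,Q_t(u))$. Since $\C$ is monotone, for any box $\tilde Q\subset Q$ with half-sides $\tilde l,\tilde l'$,
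\begin{equation}\label{e:trivial}
Z(u,\tilde Q)\le C\Big(1+\frac{\tilde l\,l'}{l\,\tilde l'}\Big)Z(u,Q).
\end{equation}
Covering the whole of $\C$ also gives $Z_t\le C^k\L$ for $t\ge t_*$.

\emph{Step 2: one string of zeros.} Consider the maximal strings of zeros $[t_j,t_j+m_j]$ inside $(t_*,t_*+m]$ for which $m_j\ge m_0$, where $m_0$ is a large constant. There are at most $k$ of them, and $\sum m_j\ge m-(m_0+1)k$. Here $t_{j+1}$ is the beginning of the next such string; for the last one we put $t_{j+1}=t_j+m_j$. We shall prove that
\begin{equation}\label{e:step}
\int_IZ_{t_{j+1}}\le C^{1+k_j}e^{-cm_j}\int_IZ_{t_j},
\end{equation}
where $k_j$ is the number of ones in $[t_j,t_{j+1}]$.

Put $t=t_j$. Since $w_{t-1}=1$, we have $|\zeta_t|\ge c\delta_2$, while $|\zeta_t^u|\le C\lambda^{-m_j}$. For large $m_0$, Lemma~\ref{l:hol} thus applies to $\zeta_t^s$ with a fixed $c_*$. Put $\sigma=e^{-c'm_j}$, with $c'$ small and $m_0$ large. By H\"older continuity in $\zeta$, for every $x'$,
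\begin{equation}\label{e:approx}
f_{x',\zeta_t}=f_{x',\zeta_t^s}+O(\sigma)\ \text{ on }[-1,1].
\end{equation}
We also have $Q_{t_{j+1}}(u)\subset\sigma Q_t(u)$.

Let $I'$ be a $t$-interval and $u_0\in I'$. As $\sigma$ is small, $S(u,\sigma Q_t(u))\subset S(\tilde u,Q_t(\tilde u))$ for all $u,\tilde u\in I'$. So all the sets $S(u,\sigma Q_t(u))$, $u\in I'$, are covered by one family of at most $C\inf_{I'}Z_t/\ell_t(u_0)$ translates of $Q_t(u_0)$.

Fix one of these cells, and rescale the axes so that it becomes a square of side two. By \eqref{e:rescale} and \eqref{e:approx}, $p(u)$ becomes $\pm(z,h(z))+O(\sigma)$ up to a translation, where $h$ is as in Lemma~\ref{l:hol} and $|z|\le1$. We absorb the translation into $\C'$. Let $\mathcal N(z)$ be the number of $\sigma$-squares needed to cover the part of $S(u,\sigma Q_t(u))$ in this cell.

Extend the two rescaled curves to unbounded monotone curves. Let $\nu,\nu'$ be their arclength measures, restricted to the bounded regions which can intervene. Then
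\[
\sigma^2\mathcal N(z)\le C\,\nu\otimes\nu'\big\{(p,p'):|p'-p\mp(z,h(z))|\le C\sigma\big\}.
\]
Majorize the indicator of the ball by a nonnegative function whose Fourier transform is $O(\sigma^2)$ and is supported in $|\xi|\le1/\sigma$. Lemma~\ref{l:hol} gives
\[
\int\mathcal N(z)\,dz\le C\int_{|\xi|\le1/\sigma}(1+|\xi|)^{-\beta_0}|\hat\nu(\xi)|\,|\hat\nu'(\xi)|\,d\xi.
\]
Both measures give mass $O(\rho)$ to any ball of radius $\rho$. Hence $\int_{|\xi|\le R}(|\hat\nu|^2+|\hat\nu'|^2)\,d\xi\le CR$ for $R\ge1$. Summing over dyadic shells, we get $\int\mathcal N\,dz\le C\sigma^{\beta_0-1}$.

We now sum over the cells and undo the scaling:
\[
\int_{I'}Z(u,\sigma Q_t(u))\,du\le C\sigma^{\beta_0}\ell_t(u_0)\inf_{I'}Z_t\le C\sigma^{\beta_0}\int_{I'}Z_t.
\]
By \eqref{e:trivial} and (i), $Z_{t_{j+1}}(u)\le C^{1+k_j}Z(u,\sigma Q_t(u))$. Summing over $I'$ proves \eqref{e:step}.

\emph{Step 3: conclusion.} Let $T$ be the last of the times $t_j$, or $T=t_*$ if there is no long string. Iterating \eqref{e:step} gives
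\[
\int_IZ_T\le C^ke^{-cm}\ell\L.
\]
The assumption on $r$ ensures that $6r\le\min(\ell_T,\ell_T')$.

Let $I'$ be a $T$-interval. The $r$-neighbourhood of the graph over $I'$ has area at most $C^kr|I'|$. For $p$ in this neighbourhood and any $u\in I'$, the set $\C^r\cap(\C'^{\,r}-p)$ lies within $r$ of $S(u,Q_T(u))$. Since $\C$ is monotone, its area is at most $C^krZ_T(u)$. The integral in the statement is therefore at most $C^kr^2\int_IZ_T$.
\end{proof}

\section{Quantum coarse-grained evolution}\label{s:quantum}

\subsection{Quantum propagator and quantum noise}

We use the quantization of \cite{N}. The Hilbert space $\mathcal H_N$ has dimension $N=(2\pi\hbar)^{-1}$, and $\hat T_v$ denotes the Weyl translation by $v$. Write $M=A\circ T_v\circ\varphi_H^1$, where $H$ is a smooth time-dependent Hamiltonian on $\T^2$. Assume that $A$ is congruent modulo $2$ to a permutation matrix, so that its metaplectic quantization $\hat A$ acts on $\mathcal H_N$. Then
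\[
\hat M=\hat A\,\hat T_{v^{(N)}}\,\mathcal Te^{-2\pi iN\int_0^1\hat H(t)\,dt},\qquad
\hat\P\hat\rho=\ad(\hat M)\hat\rho=\hat M\hat\rho\hat M^{-1}.
\]
Here $\hat H=Op_N(H)$ is the Weyl quantization, and $v^{(N)}\in N^{-1}\Z^2$ is within $O(1/N)$ of $v$.

The operator $\hat\P$ is unitary on the space $L_N^2$ of matrices with the normalized Hilbert--Schmidt norm. The $\hat T_{k/N}$, with $k$ in a centred set $\Z_N^2$ of representatives modulo $N$, form an orthonormal basis of $L_N^2$. We write $\|\cdot\|_0$ for the operator norm on the subspace of traceless matrices.

To a smooth function $d(\xi)=\sum_{V\in\Z^2}c_Ve^{-2\pi iV\wedge\xi}$ on $\T^2$ we associate the \emph{multiplier}
\[
\hat d=\sum_Vc_V\ad(\hat T_{V/N}),\qquad\hat d\;\hat T_{k/N}=d(k/N)\,\hat T_{k/N}.
\]
Put $L=\eps N$. The coarse-graining operator $\hat D_\eps$ of \cite{N} is the multiplier whose coefficients $c_V$ are probabilities proportional to $K(V/L)$. By Poisson summation its symbol is
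\begin{equation}\label{e:dL}
d_L(\xi)=\frac{\sum_{\nu\in\Z^2}\tilde K(L(\xi+\nu))}{\sum_{\nu\in\Z^2}\tilde K(L\nu)},
\end{equation}
where $\tilde K$ is the symplectic Fourier transform of $K$. The noisy propagator is $\hat\P_\eps=\hat D_\eps\hat\P$.

\subsection{Spectrum of the coarse-grained propagator}

\begin{theo}\label{t:main}
Let $M$ be a nonlinear Anosov map. There are $\gamma,\eps_0,L_0,N_0>0$ such that, whenever $N\ge N_0$ and $L_0/N\le\eps\le\eps_0$,
\[
\|\hat\P_\eps^t\|_0\le Ne^{-\gamma t}\qquad\text{for all }t\ge0.
\]
Throughout this range, the spectra of $\hat\P_\eps$ and $\P_\eps$ in the annulus $\{e^{-\gamma}<|z|\le1\}$ coincide: both consist of the simple eigenvalue $1$.
\end{theo}

The second theorem covers weaker noise. Put $b(\xi)=\sin^2\pi\xi_1+\sin^2\pi\xi_2$.

\begin{theo}\label{t:weak}
Let $M$ be a nonlinear Anosov map and $\mathcal B$ a bounded subset of $C^\infty(\T^2)$. There are $c,N_0>0$ with the following property. If $d\in\mathcal B$ satisfies $d(0)=1$ and $|d|\le e^{-\kappa b}$ for some $\kappa\in(0,1]$, then
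\[
\|(\hat d\,\hat\P)^t\|_0\le Ne^{-c\kappa t}\qquad\text{for all }N\ge N_0,\ t\ge0.
\]
\end{theo}

For example, $d=(1+e^{2\pi i\xi_1}+e^{2\pi i\xi_2})/3$ satisfies the assumption with $\kappa=2/9$. It gives a channel with three Kraus operators and a gap independent of $N$.

\begin{coro}\label{c:gauss}
Let $M$ be a nonlinear Anosov map and $K(x)=e^{-\pi|x|^2}$. For $N\ge N_0$ and all $0<\eps\le\eps_0$, the spectral radius $\varrho$ of $\hat\P_\eps$ on traceless matrices satisfies
\[
c\,e^{-\pi/(\eps N)^2}\le1-\varrho\le C\,e^{-\pi/(\eps N)^2}.
\]
\end{coro}

We need two lemmas. The first handles strong noise and is proved in Appendix~\ref{a:large}.

\begin{lemm}\label{l:large}
For any sufficiently large $C_1$, put $n_1=\lceil C_1\log N\rceil$. Then $\|\hat\P_\eps^{n_1}\|_0\le N^{-1/6}$ for $N$ large and $N^{-3/5}\le\eps\le\eps_0$.
\end{lemm}

The second is the key estimate. Call a possibly $N$-dependent symbol $d$ \emph{admissible} if
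\[
d(0)=1,\qquad|d|\le1,\qquad\|d\|_{C^j}\le A_jN^{2j/5}\quad(j\ge1),
\]
for some constants $A_j$. Let $0\le\chi_0\le1$ be smooth, equal to $1$ for $|\xi|\le\delta_0/2$ and supported in $|\xi|\le\delta_0$. Put $\chi_1=1-\chi_0$. For $w\in\{0,1\}^n$ define
\[
B_w=\widehat{\chi_{w_n}d}\;\hat\P\cdots\widehat{\chi_{w_1}d}\;\hat\P,
\qquad\text{so that}\qquad(\hat d\,\hat\P)^n=\sum_wB_w.
\]

\begin{lemm}\label{l:key}
Let $M$ be nonlinear. There are $C_*,\delta>0$ and $\beta\in(0,1)$, independent of $d$, with the following property. Let $d$ be admissible, let $N$ be large in terms of the $A_j$, and put $n=\lceil C_*\log N\rceil$. Then $\|B_w\|_0\le N^{-3\beta}$ for every word with $|w|\le\delta n$.
\end{lemm}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Decrease $\delta$ so that there are at most $N^\beta$ words with $|w|\le\delta n$. Suppose that $|d|\le\mu$ for $|\xi|\ge\delta_0/2$. Then $\|B_w\|\le\mu^{|w|}$, so the remaining words contribute at most $2^n\mu^{\delta n}$. We fix $\mu>0$ so small that this is at most $N^{-2\beta}$. Lemma~\ref{l:key} gives
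\begin{equation}\label{e:core}
\|(\hat d\,\hat\P)^n\|_0\le N^{-\beta}
\quad\text{if $d$ is admissible and $|d|\le\mu$ for $|\xi|\ge\delta_0/2$.}
\end{equation}
By \eqref{e:dL}, this applies to $d_L$ when $L_0\le L\le N^{2/5}$ and $L_0$ is large. The range $L\ge N^{2/5}$ is covered by Lemma~\ref{l:large}. Taking powers gives the norm bound. The statement on the spectra follows from it and from Lemma~\ref{l:classical}, once $\gamma\le\gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weak}]
Put $d_z=d\,e^{-zb}$ and $F(z)=e^{z^2}(\hat d_z\hat\P)^n$. Choose $z_0\ge1$ such that $e^{-z_0b}\le\mu$ for $|\xi|\ge\delta_0/2$. On the strip $-\kappa\le{\rm Re}\,z\le z_0$ we have $|d_z|\le1$. In particular $\|F\|_0\le e^{\kappa^2}$ on its left edge.

On the right edge, $\|F\|_0\le e^{z_0^2}N^{-\beta}$. This follows from \eqref{e:core} when $|{\rm Im}\,z|\le\log N$, and from the factor $e^{z^2}$ otherwise. With $\vartheta=\kappa/(\kappa+z_0)$, the three-lines theorem gives
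\[
\|(\hat d\,\hat\P)^n\|_0\le\big(e^{\kappa z_0+z_0^2}N^{-\beta}\big)^\vartheta\le N^{-\beta\vartheta/2}
\]
for large $N$. It remains to take powers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:gauss}]
For $L\ge L_0$, use Theorem~\ref{t:main}. For $L\le L_0$, the symbols $d_L$ are positive by \eqref{e:dL} and form a bounded subset of $C^\infty$. From $1-d_L=\sum_Vc_V(1-\cos2\pi V\wedge\xi)$ we get
\[
ce^{-\pi/L^2}b\le1-d_L\le Ce^{-\pi/L^2}.
\]
Theorem~\ref{t:weak} gives the lower bound on $1-\varrho$. On traceless matrices $|\det\hat\P_\eps|=\prod_{k\ne0}d_L(k/N)$, so $\varrho\ge\min d_L$. This gives the upper bound.
\end{proof}

\section{Proof of the key estimate}\label{s:proof}

\subsection{Localization on pairs of orbits}\label{s:loc}

The formulas defining $\hat\P$ and $\hat d$ also make sense on the space $\mathcal K$ of Hilbert--Schmidt operators on $L^2(\R)$. The Bloch decomposition of $L^2(\R)$ \cite{BDB} writes any product of these operators as a direct integral. The norms of its fibres depend continuously on the Bloch angles, and the fibre at zero is the torus operator. So the norm on $L_N^2$ is at most the norm on $\mathcal K$.

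The phase space of $\mathcal K$ is $\R^4\ni Z=(x,y)$, with coherent states $\varphi_Z=|x\rangle\langle y|$. We write $MZ=(Mx,My)$. On $\mathcal K$ we have $\hat d=d(\hat x-\hat y)$, the two components of $\hat x-\hat y$ being commuting operators.

Let $\|\cdot\|_{Z,j}$ be the Sobolev norm of order $j$ defined by the harmonic oscillator centred at $Z$, in units of $\sqrt\hbar$. Let $\hat U_Z$ be the metaplectic operator, with a suitable phase, of the affine map tangent to $M\times M$ at $Z$. We use the standard estimates for the propagation of wave packets \cite[Chapter 4]{CR}:
\begin{equation}\label{e:wp}
\begin{gathered}
\|\hat\P\psi\|_{MZ,j}+\|\hat U_Z\psi\|_{MZ,j}\le C_j\|\psi\|_{Z,j},\qquad
\|(\hat\P-\hat U_Z)\psi\|\le CN^{-1/2}\|\psi\|_{Z,3},\\
\|(\hat d-d(x-y))\psi\|\le CN^{-1/2}\|\nabla d\|_\infty\|\psi\|_{Z,1}.
\end{gathered}
\end{equation}
To recall their origin, centre the Hamiltonian on the trajectory and rescale by $\sqrt\hbar$. It becomes its quadratic part plus a remainder $O(\hbar^{1/2}|Z|^3)$, and all its derivatives of order at least two are bounded. The first line then follows from the formulas of Gronwall and Duhamel. In these units, replacing $v$ by $v^{(N)}$ is a translation by $O(N^{-1/2})$. The second line follows from the spectral theorem.

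Let $\F\psi(Z)=N\langle\varphi_Z,\psi\rangle$ be the Bargmann isometry from $\mathcal K$ into $L^2(\R^4)$. Fix a small $\eta\in(0,1/40)$ and put
\[
r=N^{-1/2+\eta}.
\]
Consider $O(\log N)$ symbols with $|d_t|\le1$ and $\|d_t\|_{C^j}\le A_j'N^{9j/20}$. Then $\F\hat d_t\hat\P\F^*=B_t+O(N^{-\infty})$, where the kernel of $B_t$ is supported on the pairs $(Z_t,Z_{t-1})$ with
\begin{equation}\label{e:supp}
|Z_t-MZ_{t-1}|\le2r,\qquad{\rm dist}(x_t-y_t,\ {\rm supp}\,d_t)\le r.
\end{equation}
This follows from Schur's test and three observations.
\begin{itemize}
\item By \eqref{e:wp}, $\langle\varphi_W,\hat\P\varphi_Z\rangle$ decays rapidly in $\sqrt N\,|W-MZ|$.
\item The Fourier coefficients $c_V$ of $d_t$ decay rapidly beyond $|V|=N^{9/20}$, so $\hat d_t$ only involves translations much shorter than $r$, up to negligible terms.
\item In the state $\varphi_Z$, the variable $\hat x-\hat y$ is Gaussian, with centre $x-y$ and width $O(\sqrt\hbar)$.
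\end{itemize}
The kernel of a product of the $B_t$ is an integral over sequences satisfying \eqref{e:supp}. By the shadowing lemma, \emph{each such sequence stays within $Cr$ of a true pair of orbits.}

\subsection{Words without a central excursion}

Suppose that $w_t=0$ for all $t\in[n/3,2n/3]$. Put $W=\widehat{\chi_0d}\,\hat\P$. If $C_*$ is large, then $B_w$ contains the factor $W^{3n_1}$, with $n_1$ as in Lemma~\ref{l:large}.

Let $d'$ be the Gaussian symbol \eqref{e:dL} for $\eps'=N^{-3/5}$. Put $W'=\widehat{\chi_0d'}\,\hat\P$, so that $W'=\hat\P_{\eps'}+O(N^{-\infty})$. We replace the $n_1$ middle factors of $W^{3n_1}$ by $W'$, one at a time. Each replacement produces a product containing the symbol $\chi_0(d-d')$, with at least $n_1$ symbols supported in $|\xi|\le\delta_0$ on either side.

Split $\chi_0(d-d')$ with a smooth cutoff at $|\xi|\asymp N^{-9/20}$. The inner part is $O(N^{-1/20})$, by admissibility. For the outer part, apply Section~\ref{s:loc}. If $C_1$ is large, \eqref{e:run} shows that any shadowing pair of orbits satisfies $|x-y|\le1/N$ at this time. Since $r\ll N^{-9/20}$, no sequence satisfies \eqref{e:supp}, and the outer part contributes $O(N^{-\infty})$.

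All factors preserve traceless matrices, so Lemma~\ref{l:large} gives
\[
\|B_w\|_0\le\|W'^{\,n_1}\|_0+Cn_1N^{-1/20}\le N^{-1/25}.
\]

\subsection{Words with a central excursion}

Suppose now that $w_{t_*}=1$ for some $t_*\in[n/3,2n/3]$. The parameters are chosen in the following order. We first take $c_0>0$ small, and put
\[
n_0=\lfloor c_0\log N\rfloor,\qquad c_1=c_0\Lambda_-,\qquad
m=\Big\lfloor\frac{c_1\log N}{2\Lambda_+}\Big\rfloor.
\]
We then take $C_*$ large, and finally $\eta\le c_0$ and $\delta$ small.

We write $F\lessapprox G$ if $F\le N^{C(\eta+\delta)}G$ for large $N$, with $C$ independent of $\eta$ and $\delta$. For instance, $C^{|w|}\lessapprox1$ and $Nr^2\lessapprox1$.

\paragraph{Step 1: choice of a time window.}
Apply Section~\ref{s:loc} with $d_t=\chi_{w_t}d$. Put $\ell_*=rN^{c_1}$. For $Z=(x,y)$, let $j(Z)\le C\log N$ be the least $j$ with $J_j(M^{-j}x)\ge1/\ell_*$. In the product $B_n\cdots B_1$, insert at time $t_*$ the partition of unity $\sum_j1_{\{j(Z)=j\}}$. It suffices to bound each of the resulting $O(\log N)$ terms.

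Fix $j$, and put $\tau=t_*-j$ and $\tau'=\tau-n_0$. A pair of orbits shadowing a contributing sequence follows $w$. It also satisfies
\begin{equation}\label{e:stop}
J_{t_*-\tau}(x_\tau)\asymp1/\ell_*.
\end{equation}
This holds by bounded distortion, because during $j$ backward steps an error $Cr$ grows at most to $Cr/\ell_*\ll1$.

Call the pairs of orbits with these two properties \emph{relevant}. Let $\Omega_t\subset\R^4$ be the $Cr$-neighbourhood of the set of their positions at time $t$. Inserting $1_{\Omega_\tau}$ and $1_{\Omega_{\tau'}}$ does not change our term, and every factor has norm at most $1+O(N^{-\infty})$. So it suffices to bound
\begin{equation}\label{e:window}
\big\|1_{\Omega_\tau}\,B_\tau\cdots B_{\tau'+1}\,1_{\Omega_{\tau'}}\big\|.
\end{equation}
For $C_*$ large we have $[\tau',t_*+m]\subset[n/4,3n/4]$. By (ii) of Section~\ref{s:words}, the relevant pairs then fall into $\lessapprox1$ classes. At the times $\tau$ and $\tau'$, the maps $g_{\zeta_t}$ belonging to one class are uniformly within $1/N$ of each other.

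\paragraph{Step 2: linearization.}
The kernel in \eqref{e:window} links $Z$ to $W$ only if some pair of orbits passes within $Cr$ of $Z$ and, $n_0$ steps later, within $Cr$ of $W$. In particular $|Z-M^{-n_0}W|\le R$, where $R=Ce^{\Lambda_+n_0}r$.

Cut $\R^4$ into cubes of side $R$. The sets linked to the different cubes have bounded overlap, so it is enough to treat one cube meeting $\Omega_{\tau'}$. Choose a relevant pair $\bar Z_t=(\bar x_t,\bar y_t)$ passing within $Cr$ of it. At the times $t=\tau'$ and $t=\tau$, use the affine coordinates
\[
x=\bar x_t+ue^u(\bar x_t)+se^s(\bar x_t),\qquad
y=\bar y_t+u'e^u(\bar y_t)+s'e^s(\bar y_t).
\]
All the points involved are within $N^{-1/2+Cc_0}$ of $\bar Z_t$. For small $c_0$, all the quadratic errors below are therefore smaller than $r$.

Put $J=J_{n_0}(\bar x_{\tau'})$ and $J'=J_{n_0}(\bar y_{\tau'})$. By (i), $J\lessapprox J'\lessapprox J$. Up to an error $r$, the map $M^{n_0}\times M^{n_0}$ is diagonal in our coordinates. It multiplies $u,u'$ by $\pm J,\pm J'$, and $s,s'$ by factors of moduli $\asymp1/J,1/J'$.

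Cut the cube into boxes $\Pi$ with sides $r,r,Jr,J'r$ in the directions $u,u',s,s'$. Each is linked to a box $\Pi^+$ with sides $CJr,CJ'r,Cr,Cr$. The boxes $\Pi^+$ have bounded overlap, so it is enough to treat one box $\Pi$.

If $F$ is supported in $\Pi$, then $\|\F^*F\|_{\bar Z_{\tau'},3}\le N^{Cc_0}\|F\|$. Apply \eqref{e:wp} at each of the $n_0$ steps, using $\|\nabla d_t\|_\infty\le CN^{2/5}$. This gives
\[
B_\tau\cdots B_{\tau'+1}F=z\,\F\hat U\F^*F+O(N^{-1/10+Cc_0}\|F\|),
\]
where $z$ is a constant with $|z|\le1$ and $\hat U$ quantizes the diagonal map. For small $c_0$ the error is $O(N^{-1/20}\|F\|)$.

Let $Y$ be the $r$-neighbourhood of the projection of $\Omega_{\tau'}\cap\Pi$ on the $(s,s')$-plane. Let $X$ be the $r$-neighbourhood of the projection of $\Omega_\tau\cap\Pi^+$ on the $(u,u')$-plane. Coherent states have Gaussian tails at the scale $\sqrt\hbar\ll r$. Up to $O(N^{-1/20})$, the norm to be bounded is therefore at most that of $1_X(\hat u,\hat u')\,\hat U\,1_Y(\hat s,\hat s')$. By the exact Egorov property of $\hat U$, this equals the norm of
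\[
T=1_{X_0}(\hat u,\hat u')\,1_Y(\hat s,\hat s'),\qquad
X_0=\{(u,u'):\pm(Ju,J'u')\in X\}.
\]

\paragraph{Step 3: an uncertainty principle.}
Between the $(s,s')$ and $(u,u')$ representations, $T$ has on $X_0\times Y$ the kernel $CNe^{iN(a_1us-a_2u's')}$, with $|a_1|,|a_2|\asymp1$. Introduce the additive energy
\[
E(X)=\int|\hat1_X|^4=\int_X\int_X\big|X\cap(X+p_3-p_1)\big|\,dp_1\,dp_3\le|X|^3.
\]
Compute the kernel of $T^*T$ and apply the Cauchy--Schwarz inequality:
\[
\|T\|^4\le\|T^*T\|_{HS}^2\le CN^3\,E(X_0)^{1/2}E(Y)^{1/2}.
\]
Since $E(X_0)=(JJ')^{-3}E(X)$, we obtain
\begin{equation}\label{e:fup}
\|T\|^8\le CN^6(JJ')^{-3}E(X)\,|Y|^3.
\end{equation}

\paragraph{Step 4: the sets $X$ and $Y$.}
Put $\L=C(J+J')r$. Since $J\ge cN^{c_1}$, we may assume that $\L$ exceeds any fixed multiple of $\ell_*$.

At each of the times $\tau'$ and $\tau$, the relevant pairs of one class satisfy $y=g_\zeta x+O(1/N)$ for a single $\zeta$. The map $g_\zeta$ preserves the oriented foliations. In local product coordinates centred at any pair $(x,g_\zeta x)$, it therefore reads
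\[
(u,s)\mapsto(f_{x,\zeta}(u),\tilde f(s)),
\]
with $\tilde f$ increasing. As $e^u$ and $e^s$ are $C^1$, these product coordinates differ from our affine ones by a translation and by quadratic errors.

Hence each of $X$ and $Y$ lies within $Cr$ of $\lessapprox1$ monotone curves of length at most $\L$. In particular
\[
|X|\lessapprox r\L,\qquad|Y|\lessapprox r\L.
\]

Within each class, consider the relevant pairs passing within $Cr$ of $\Pi^+$ at time $\tau$. Choose among them a maximal family whose $u$-coordinates are $c\ell_*$-separated. By \eqref{e:stop}, $X$ is covered by $\lessapprox\L/\ell_*$ translates of sets $\G^{Cr}$, where $\G$ is a graph as in Proposition~\ref{p:energy}, with $\ell\asymp\ell_*$ and with the origin of time placed at $\tau$.

We have $e^{-\Lambda_+m}\ell_*\ge rN^{c_1/2}$, so for small $\delta$ the proposition applies with $Cr$ in place of $r$. Use it for the $p_1$-integral in $E(X)$, with $\C$ and $\C'-p_3$ among the curves covering $X$:
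\[
E(X)\lessapprox|X|\cdot\frac{\L}{\ell_*}\cdot e^{-cm}(r\ell_*)(r\L)\lessapprox e^{-cm}(r\L)^3.
\]
Inserting these bounds in \eqref{e:fup} gives
\[
\|T\|^8\lessapprox e^{-cm}(Nr^2)^6\,\frac{(J+J')^6}{(JJ')^3}\lessapprox e^{-cm}.
\]

\paragraph{End of the proof of Lemma~\ref{l:key}.}
We have shown that $\|B_w\|\lessapprox e^{-cm/8}+N^{-1/20}$. The right-hand side is bounded by a negative power of $N$ which does not depend on $\eta$ or $\delta$. Taking these two parameters small enough gives $\|B_w\|\le N^{-3\beta}$ for some $\beta>0$. Together with the previous subsection, this proves the lemma.\hfill$\square$

\section{On the role of nonlinearity}\label{s:linear}

Nonlinearity was used only in Step 1 of Lemma~\ref{l:hol}, but it cannot be dropped. The following statement is an explicit form of the obstruction found in \cite{N}.

\begin{prop}
Let $M=A$ be linear and $K$ Gaussian. For infinitely many $N$ and all $\eps>0$, the operator $\hat\P_\eps$ has a traceless eigenvector whose eigenvalue has modulus at least $\exp(-C(\eps N)^2/\log N)$.
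\end{prop}

\begin{proof}
We have $A^n-A^{-n}=u_n(A-A^{-1})$, with integers $u_n$ satisfying $|u_n|\asymp\lambda^n$. Take $N=|u_n|$ and $k=(1,0)$, so that $A^nk\equiv A^{-n}k$ modulo $N$. Since $\hat\P\hat T_{k'/N}=\hat T_{Ak'/N}$ for every $k'$, the matrix $\hat T_{A^{-n}k/N}$ is an eigenvector of $\hat\P_\eps^{2n}$. Its eigenvalue is
\[
\pm\prod_{-n<t\le n}d_L(A^tk/N).
\]
Pairing $\nu$ with $-\nu$ in \eqref{e:dL} shows that $d_L(\xi)\ge e^{-\pi L^2|\xi|^2}$. Since $\sum_{|t|\le n}|A^tk|^2\le CN^2$, the product is at least $e^{-CL^2}$. Take its $2n$-th root.
\end{proof}

For a linear map the gap thus closes along a subsequence whenever $\eps N=o(\sqrt{\log N})$. An arbitrarily small fixed perturbation which changes the multiplier of one periodic orbit restores it for every $\eps\gtrsim1/N$.

\section*{General conclusion}

For a nonlinear Anosov map, noise at the scale of the quantum lattice is necessary and sufficient for the quantum propagator to share the gap property of the classical one. No arithmetic condition on $N$ and no logarithmic margin are needed.

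The rate $\gamma$ produced by our proof is not explicit, and we do not claim that it equals the classical rate. In particular, the annulus of Theorem~\ref{t:main} contains no Ruelle resonance other than unity. Which further resonances survive when $1\ll\eps N\ll\sqrt{\log N}$ is left open. We have also not treated the maps that are smoothly conjugate to a linear map without being linear.

\appendix
\section{Appendix}

\subsection{Regularity of the one-form $\omega$}\label{a:reg}

Since $e^u$ and $e^s$ are $C^{1+\alpha}$, it suffices to show that $d\phi(e^u)$ is $C^{1+\alpha'}$ for some $\alpha'>0$. Let $\mathsf k$ be the curvature of the unstable leaves, and let $e^\perp$ be their unit normal. Differentiating $\phi=\log|dM\,e^u|$ along a leaf gives
\[
d\phi(e^u)=J_1^{-2}\,\big\langle dM\,e^u,\ d^2M(e^u,e^u)+\mathsf k\,dM\,e^\perp\big\rangle,
\]
so we only need to consider $\mathsf k$.

Area preservation gives $\mathsf k\circ M=\pm J_1^{-3}(\mathsf k+G)$, where $G=dM\,e^u\wedge d^2M(e^u,e^u)$ is $C^{1+\alpha}$. Since $\mathsf k$ is bounded,
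\[
\mathsf k=\sum_{t\ge1}(\pm1)^t\,(J_t^{-3}G)\circ M^{-t}.
\]
We have $\|dM^{-j}(x)\|\asymp J_j(M^{-j}x)$. The $t$-th term and its gradient are therefore $O(J_t(M^{-t}x)^{-2})=O(e^{-2\Lambda_-t})$, while its $C^{1+\alpha}$ norm is at most $C^t$. By interpolation, the series converges in $C^{1+\alpha'}$ for small $\alpha'$.

\subsection{Strong noise: proof of Lemma~\ref{l:large}}\label{a:large}

The map $Op_N$ is isometric on functions whose Fourier support lies in a translate of $\Z_N^2$. Summing over translates gives
\[
\|Op_N(f)\|\le\|f\|_{L^2}+CN^{-2}\|f\|_{H^2}.
\]
The Moyal bracket of two Fourier modes $k,k'$ is their Poisson bracket with $k\wedge k'$ replaced by $\frac N\pi\sin(\pi k\wedge k'/N)$. The difference between these two numbers is $O(N^{-2}|k|^3|k'|^3)$. Egorov's property is exact for $A$, and $|v^{(N)}-v|\le C/N$. Duhamel's formula therefore gives
\[
\|\hat\P\,Op_N(f)-Op_N(\P_Mf)\|\le C\big(N^{-1}\|f\|_{H^1}+N^{-2}\|f\|_{H^3}+N^{-4}\|f\|_{H^5}\big).
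\]
Since $L\ge N^{2/5}$, formula \eqref{e:dL} gives $d_L(k/N)=\tilde K(\eps k)+O(N^{-\infty})$ for $k\in\Z_N^2$. Hence
\[
\|\hat D_\eps Op_N(f)-Op_N(D_\eps f)\|\le C\big(N^{-1}\|f\|_{L^2}+N^{-2}\|f\|_{H^2}\big).
\]
Now $\|D_\eps g\|_{H^j}\le C_j\eps^{-j}\|g\|_{L^2}$ and $\eps\ge N^{-3/5}$. Combining these estimates,
\begin{equation}\label{e:one}
\hat\P_\eps Op_N(D_\eps g)=Op_N(D_\eps\P_MD_\eps g)+O(N^{-1/5}\|g\|_{L^2}).
\end{equation}

Let $\hat\rho$ be traceless of norm one. Write $\hat\P\hat\rho=Op_N(g)$, where $g\in L_0^2$ has norm one and Fourier support in $\Z_N^2$. Then $\hat\P_\eps\hat\rho=Op_N(D_\eps g)+O(N^{-1})$. Iterating \eqref{e:one}, and using $\|Op_N(D_\eps g')\|\le C\|g'\|_{L^2}$, we obtain
\[
\|\hat\P_\eps^{t+2}\hat\rho\|\le C\|\P_\eps^t\|_{L_0^2}+C(t+2)N^{-1/5}.
\]
By Lemma~\ref{l:classical}, this is at most $N^{-1/6}$ when $t+2=\lceil C_1\log N\rceil$ with $C_1$ and $N$ large.\hfill$\square$

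\end{document}
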